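\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{conjintro}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Tc}{\mathbf{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hf}{\mathrm{H}^1_{\mathrm{f}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
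\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tam}{\mathrm{Tam}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title{On the refined Kolyvagin conjecture at all odd non-Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove W.~Zhang's refinement of Kolyvagin's conjecture for every odd prime $p$, including $p=3$. There is no condition on the reduction of the elliptic curve at $p$, or on the decomposition of $p$ in the imaginary quadratic field. For curves without complex multiplication, the mod $p$ representation need only be irreducible. By raising the level at primes whose Frobenius is close to a complex conjugation, we show that the conjecture is equivalent to Kato's Main Conjecture for the curve and its quadratic twist. We then derive the latter from a theorem of Fouquet and Wan on Eisenstein congruences.
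\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Continuing the work of \cite{BCGS}, Castella and Sano \cite{CS} showed that the refined Kolyvagin conjecture for an elliptic curve $E/\Q$ is equivalent to an anticyclotomic Main Conjecture. They assume that $p>3$ is good ordinary and unramified in the imaginary quadratic field, and that the mod $p$ representation is surjective. The conjecture follows for such $p$ when $p$ splits. It is stated, however, for all odd $p$ with surjective representation. Here we treat it in that generality, and we also weaken surjectivity to irreducibility.

\subsection{Main results}

\subsubsection{Derived Heegner classes}
Let $E/\Q$ have conductor $N$, let $\phi:X_0(N)\to E$ be a modular parametrization with Manin constant $c_\phi$, and write $\Tam_E$ for the product of the Tamagawa numbers $c_\ell$. Let $K$ be an imaginary quadratic field of discriminant $-D<-4$ such that
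\begin{equation}\label{Heeg}\tag{Heeg}
\text{all prime factors of $N$ are split in $K$,}
\end{equation}
and let $p$ be an odd prime such that
\begin{equation}\label{irr}\tag{irr}
\text{$E[p]$ is an irreducible $G_\Q$-module.}
\end{equation}
Put $T=T_pE$. A \emph{Kolyvagin prime} is a prime $\ell\nmid Np$, inert in $K$, with $\ell+1\equiv a_\ell\equiv0\pmod p$. For a squarefree product $r>1$ of such primes, let $I_r\subset\Z_p$ be the ideal generated by $\ell+1$ and $a_\ell$ for all $\ell\mid r$. Kolyvagin's derivative of the Heegner point of conductor $r$ is a class
\[
\kappa_r\in\rH^1_{\mathcal F(r)}(K,T/I_rT)\cong\Z_p/I_r\oplus M_r\oplus M_r,
\]
where $\mathcal F(r)$ is the Selmer structure which is transverse at $r$ and given by the Kummer images elsewhere (see \cite{How1} and Lemma~\ref{lem:sel}). Let $\mathscr M(r)$ be the exponent of the largest power of $p$ dividing $\kappa_r$ in this group, with $\mathscr M(r)=\infty$ if $\kappa_r=0$. Writing $\nu(r)$ for the number of prime factors of $r$, set
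\[
\mathscr M_\infty=\lim_{\nu\to\infty}\ \min\{\mathscr M(r):\nu(r)=\nu\}.
\]

\subsubsection{Refined Kolyvagin's conjecture}
Kolyvagin \cite{Kol} conjectured that $\mathscr M_\infty$ is finite. Its value is predicted by \cite[Conj.~4.5]{Zh2}, which we give in the form considered in \cite{CS}.

\begin{conjintro}[W.~Zhang]
If $p$ is odd, $G_\Q\to\mathrm{Aut}(E[p])$ is surjective and $p\nmid c_\phi$, then $\mathscr M_\infty=\ord_p(\Tam_E)$.
\end{conjintro}

\subsubsection{Results}
Let $\Q_\infty/\Q$ be the cyclotomic $\Z_p$-extension, and $E^K$ the twist of $E$ by $K$.

\begin{thmintro}\label{thmA}
Suppose that $E$ has no complex multiplication, and let $p$ be an odd prime satisfying \eqref{irr}. Then every $\kappa_r$ is divisible by $c_\phi\Tam_E$, and the following are equivalent:
\begin{itemize}
\item[(i)] $\mathscr M_\infty=\ord_p(c_\phi\Tam_E)$.
\item[(ii)] Kato's Main Conjecture~\ref{conj:kato} for $\Q_\infty/\Q$ holds for both $E$ and $E^K$.
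\end{itemize}
\end{thmintro}

\begin{thmintro}[Refined Kolyvagin's conjecture]\label{thmB}
Under the hypotheses of Theorem~\ref{thmA}, we have $\mathscr M_\infty=\ord_p(c_\phi\Tam_E)$. More precisely, for every $r$,
\[
\Z_p\cdot\kappa_r=c_\phi\cdot\Tam_E\cdot\#M_r\cdot\rH^1_{\mathcal F(r)}(K,T/I_rT).
\]
In particular, Zhang's conjecture holds for all odd primes.
\end{thmintro}

The last assertion follows because a curve with surjective mod $p$ representation, for $p$ odd, has no complex multiplication. Theorem~\ref{thmB} relies on \cite[Thm.~4.41]{FW}, recalled in Theorem~\ref{thm:FW}, which to our knowledge has appeared only as a preprint. Theorem~\ref{thmA} is independent of it. We prove nothing about $p=2$, Eisenstein primes, or CM curves.

\subsection{Outline of the proofs}

We follow the level-raising strategy of Bertolini--Darmon \cite{BD}, W.~Zhang \cite{Zh1} and Sweeting \cite{Swe}. The admissible primes of \cite{BD} satisfy $q\not\equiv\pm1\pmod p$, so there are none when $p=3$. As in \cite{Swe} we use weaker ones: our primes $q$ are congruent to $-1$ modulo $p$, but not modulo a high power of $p$. The proof of Theorem~\ref{thmA} has three parts.
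\begin{itemize}
\item[(A)] The index of every $\kappa_r$ is expressed through a single toric period modulo $p^m$ on a definite quaternion algebra (Theorem~\ref{thm:rigid}). This adapts Howard's bipartite Euler systems \cite{How2}. Multiplicity one is not available, and we prove it up to a bounded error.
\item[(B)] The quaternion algebra can be chosen so that the eigenform modulo $p^m$ lifts to a newform $g$ with trivial Selmer group (Proposition~\ref{prop:lift}). The toric period then measures the failure of Kato's conjecture for $g$ and its twist, which in turn is tied to Kato's conjecture for $E$ and $E^K$.
\item[(C)] Kato's divisibility holds integrally under \eqref{irr} alone (Theorem~\ref{thm:int}). The integral statement in \cite{Kat} needs the $p$-adic image to contain $\mathrm{SL}_2(\Z_p)$, and it omits one height one prime. For $p=3$ both restrictions matter, even when the mod $3$ representation is surjective.
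\end{itemize}
For Theorem~\ref{thmB} we apply the same comparison to $g$ over a second quadratic field, chosen so that the theorem of Fouquet--Wan applies. That theorem concerns levels prime to $p$, and we reach $g$ through congruences with forms of large weight.

\subsection{Comparison to previous works}

\subsubsection{On the refined Kolyvagin's conjecture}
Jetchev \cite{Jet} proved, under some hypotheses, that $\mathscr M_\infty\geq\ord_p(c_\ell)$ for each $\ell$. For good ordinary $p\geq5$, the conjecture was proved in \cite{Zh1} under ramification hypotheses that force $p\nmid\Tam_E$, and in \cite{BCGS} for split $p$. The equivalence in \cite{CS} also covers inert ordinary primes. Finiteness of $\mathscr M_\infty$ at non-ordinary primes has been obtained, under further hypotheses, by Sweeting \cite{Swe}, Kim \cite{Kim} and Lei--Zhao \cite{LZ}. When $E/K$ has analytic rank one, the conjecture is a consequence of the Birch--Swinnerton-Dyer formula, a proof of which in that case is announced in \cite{OAI}. We do not use that work, and the rank here is arbitrary.

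\subsubsection{On the methods}
Killing an adjoint Selmer group with auxiliary primes is Ramakrishna's idea. The version with bounded errors is due to Fakhruddin--Khare--Patrikis \cite{FKP}, and was applied to Heegner points in \cite{Swe}. Our period comparison is that of Ribet--Takahashi \cite{RT}, with a simplification in the spirit of Khare \cite{Kha}. Passing a divisibility from higher weight to weight two by congruences is an idea of Skinner, used in the anticyclotomic setting in \cite{Cas}. Euler system bounds without a large image hypothesis are also the subject of the recent preprint \cite{HR}, whose results we do not use.

\section{Kato's Main Conjecture}

\subsection{Preliminaries}

Throughout, $p$ is odd, $\ord=\ord_p$, and $\len$ denotes $\Z_p$-length. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$. Call a newform $f\in S_2(\Gamma_0(N))$ \emph{eligible} if it has no complex multiplication, its Fourier coefficients lie in $\Z_p$, and its residual representation $\bar\rho$ is irreducible (hence absolutely irreducible). Quadratic twists of eligible forms are eligible. Let $\varphi_f:T_pJ_0(N)\twoheadrightarrow T_f$ be the torsion-free $f$-isotypic quotient, and put $V_f=T_f\otimes\Q_p$ and $A_f=V_f/T_f$. The image of $G_\Q$ in $\mathrm{GL}(T_f)$ is open, all stable lattices in $V_f$ are homothetic, and $T_f\cong\Hom(T_f,\Z_p(1))$.

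Let $\omega_f=2\pi if(z)dz$. Choose periods $\Omega_f^\pm$ such that the numbers $\int_\gamma\omega_f/\Omega_f^\pm$, for $\gamma\in\rH_1(X_0(N),\Z)^\pm$, lie in the Hecke field and generate $\Z_p$. For $F/\Q_p$ finite, let $\log_f:\Hf(F,V_f)\to F$ be the linear map taking the Kummer class of $P\in J_0(N)(F)$ to the abelian integral $\int^P\omega_f$.

Let $\chi$ be trivial, or the character of an imaginary quadratic field of discriminant $-D$. Accordingly put $s_\chi=1$ or $s_\chi=\sqrt{-D}$, and set
\[
\Omega_{f,\chi}=\Omega_f^{\chi(-1)}/s_\chi,\qquad\log_{f,\chi}=s_\chi^{-1}\log_f:\Hf(\Q_p,V_f\otimes\chi)\to\Q_p.
\]
These are the period and the logarithm, for the lattice $T_f\otimes\chi$, of the rational differential $\omega_f/s_\chi$ on the $\chi$-twist of the abelian variety of $f$. That twist is isogenous to the abelian variety of $f\otimes\chi$. With $P_\ell=L_\ell(f\otimes\chi,1)^{-1}$, define the \emph{Tamagawa exponents}
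\[
t_\ell(f,\chi)=\len\rH^0(\Q_\ell,A_f\otimes\chi)-\ord P_\ell-
\begin{cases}0&\ell\neq p,\\ \ord\log_{f,\chi}\Hf(\Q_p,T_f\otimes\chi)&\ell=p.\end{cases}
\]
They vanish for $\ell\nmid Np$. Put $t(f,\chi)=\sum_\ell t_\ell(f,\chi)$.

\begin{lemma}\label{lem:tam}
Let $f$ be the newform of $E$, and suppose that $\phi$ induces a surjection $T_pJ_0(N)\to T_pE$. If $K$ satisfies \eqref{Heeg} and has character $\chi_K$, then $t(f,1)=t(f,\chi_K)=\ord(c_\phi\Tam_E)$.
\end{lemma}

\begin{proof}
The N\'eron measure of $E(\Q_\ell)$ is $c_\ell P_\ell$. For $\ell\neq p$ this gives $t_\ell(f,1)=\ord c_\ell$. For $\ell=p$, the measure is also $\#E(\Q_p)_{\rm tors}$ times the volume of the image of the N\'eron logarithm $c_\phi\log_f$. Hence $t_p(f,1)=\ord(c_pc_\phi)$. By \eqref{Heeg}, it only remains to compute $t_p(f,\chi_K)$ when $p\nmid N$. In that case $\omega_E/\sqrt{-D}$ is a N\'eron differential of $E^K$ at $p$, and $E^K$ has good reduction or type $\mathrm I_0^*$. So $c_p(E^K)\mid4$ and $t_p(f,\chi_K)=\ord c_\phi$.
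\end{proof}

\subsection{Determinantal Kato's Main Conjecture}

Let $f$ be eligible. Put $T=T_f$, $\Gamma=\Gal(\Q_\infty/\Q)$, $\Lambda=\Z_p[[\Gamma]]$ and $\Tc=T\otimes\Lambda$. Let $S$ be a finite set of primes containing those dividing $Np$, and put $\Z_S=\Z[1/S]$. By \cite[Thms.~12.4, 12.5]{Kat}, $\rH^2(\Z_S,\Tc)$ is torsion, $\rH^1(\Z_S,\Tc)$ has rank one, and the lattice $T$ determines, up to a unit, a nonzero $S$-imprimitive zeta element $z^{(S)}\in\rH^1(\Z_S,\Tc)\otimes\Q_p$. Inside $\rH^1(\Z_S,\Tc)\otimes\mathrm{Frac}(\Lambda)$, write
\[
\Lambda\cdot z^{(S)}=\lambda_f\cdot{\det}_\Lambda^{-1}\RG(\Z_S,\Tc),\qquad\lambda_f\in\mathrm{Frac}(\Lambda)^\times.
\]
Up to $\Lambda^\times$, the element $\lambda_f$ depends neither on $S$ nor on the lattice. For $\Q_\infty/\Q$, \cite[Conj.~12.10]{Kat} reads as follows (cf.~\cite[\S2.2]{CS}).

\begin{conj}[Kato]\label{conj:kato}
$\lambda_f\in\Lambda^\times$.
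\end{conj}

\begin{thm}\label{thm:int}
For every eligible $f$ we have $\lambda_f\in\Lambda$.
\end{thm}

Let $\fP$ be a height one prime of $\Lambda$. By \cite[Thm.~12.5(3)]{Kat}, $\ord_\fP\lambda_f\geq0$ unless $\fP=(p)$ or $\rH^2(\Q_p,\Tc)_\fP\neq0$. The theorem therefore follows from the next two lemmas.

\begin{lemma}
If $\rH^2(\Q_p,\Tc)_\fP\neq0$, then $\ord_\fP\lambda_f\geq0$.
\end{lemma}

\begin{proof}
By \cite[(12.5.1)]{Kat}, $V_f|_{G_{\Q_p}}$ is a nonsplit extension of a character $\eta$ with $\eta^2=1$ by $\eta(1)$. By local duality $\eta(1)$ is trivial over $\Q_p\Q_\infty$. So $p=3$ and $\eta$ is the Teichm\"uller character $\omega$. Thus $f=f_1\otimes\omega$ with $f_1$ split multiplicative at $3$, and $\fP$ is the unique prime at which the rank one quotient $\Tc^-$ of $\Tc$ specializes to $\Z_p(1)$. If $\iota$ is the standard involution of $\Lambda$, then $\fP^\iota\neq\fP$, so $\ord_{\fP^\iota}\lambda_f\geq0$.

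At both $\fP$ and $\fP^\iota$, the Coleman map identifies $\det^{-1}\RG(\Q_p,\Tc^-)$ with $\Lambda$. This is Coleman's exact sequence: at $\fP^\iota$ the map is an isomorphism and $\rH^2=0$, while at $\fP$ it has a simple pole on a norm-compatible system of uniformizers and $\rH^2$ has length one. The map sends the primitive zeta element to the $\omega$-branch $L_p$ of the $p$-adic $L$-function of $f_1$ \cite[Thm.~16.6]{Kat}. Let $C$ be the Selmer complex with Greenberg's condition at $p$ and the unramified condition elsewhere. We obtain
\[
\ord_{\mathfrak Q}\lambda_f=\ord_{\mathfrak Q}L_p-\mathrm{length}\,\rH^2(C)_{\mathfrak Q}\qquad(\mathfrak Q=\fP,\fP^\iota).
\]
Both terms on the right are invariant under $\iota$: the first by the functional equation \cite[\S I.17]{MTT}, the second by duality \cite[\S8.9]{Nek2}. Hence $\ord_\fP\lambda_f=\ord_{\fP^\iota}\lambda_f\geq0$.
\end{proof}

\begin{lemma}
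$\ord_{(p)}\lambda_f\geq0$.
\end{lemma}

\begin{proof}
Put $R=\Lambda_{(p)}$, $\fo=\Lambda/p\Lambda$, $\fk=\mathrm{Frac}(\fo)$, $M=\Tc/p\Tc$ and $M^*=\Hom_\fo(M,\fo)(1)$. Every prime $\ell\neq p$ has Frobenius $\Fr_\ell$ of infinite order in $\Gamma$. Over $R$, therefore, its Euler factor is a unit and its local cohomology vanishes. In particular $\RG(\Z_S,\Tc)_R$ does not change when $S$ grows. Represent it by a matrix $B_0:R^{a+1}\to R^a$, in degrees $1$ and $2$, with $B_0\equiv0\pmod p$. We must show that $z^{(S)}$ is an $R$-multiple of the vector of signed maximal minors of $B_0$. By \cite[Thm.~12.6, Ex.~13.3]{Kat}, $z^{(S)}$ is, up to $R^\times$, the bottom class of an Euler system with coefficients in $T$. Enlarge $S$ to contain the primes excluded from its levels.

\emph{Step 1.} For $\ell\notin S$ with $\ell\equiv1\pmod p$, let $\eta_\ell$ be an $\F_p$-valued character of conductor $\ell$. Cup product with $\eta_\ell$ defines
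\[
\beta_\ell:\rH^1(\Z_S,M_\fk)\to\rH^2(\Z_{S\cup\{\ell\}},M_\fk)=\rH^2(\Z_S,M_\fk).
\]
We claim that, for every $b$, the $\beta_\ell$ with $\ell\equiv1\pmod{p^b}$ span the space of all $\fk$-linear maps.

Suppose not. By Poitou--Tate duality there are linearly independent $x_1,\dots,x_s\in\rH^1(\Z_S,M)$ and compactly supported classes $y_i\in\rH^1_c(\Z_S,M^*)$, not all torsion, such that $\sum_i\langle x_i\cup\eta_\ell,y_i\rangle=0$ for all these $\ell$. Fix cocycles representing them. Take $\ell$ with $\Fr_\ell$ trivial on $T/pT$, so that it acts on $M$ by a scalar $1+v_\ell\neq1$. The class $y_i$ extends uniquely to $\rH^1_c(\Z_{S\cup\{\ell\}},M_\fk^*)$, its trivialization at $\ell$ being $(\Fr_\ell-1)^{-1}y_i(\Fr_\ell)$. Modulo $M^*$, the extended class is the boundary of this element of $\rH^0(\Q_\ell,M^*_\fk/M^*)$. The localization of $x_i\cup\eta_\ell$ in $\rH^2(\Q_\ell,M)\cong M/v_\ell M$ is $x_i(\Fr_\ell)$. So, for a unit $u_\ell$,
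\[
0=\sum_i\langle x_i\cup\eta_\ell,y_i\rangle\equiv u_\ell v_\ell^{-1}\sum_i\langle x_i(\Fr_\ell),y_i(\Fr_\ell)\rangle\pmod\fo.
\]
Let $L=\Q(T/pT,\mu_{p^\infty})$, and consider the biadditive form $\Psi(g,g')=\sum_i\langle x_i(g),y_i(g')\rangle$ on $G_L$. When $\Fr_\ell$ tends to $g\in G_L$, the scalar $v_\ell$ tends to $0$, and so $\Psi(g,g)=0$. Thus $\Psi$ is antisymmetric. Choose $\gamma\in G_\Q$ trivial on $T/pT$ and acting on $M$ by a scalar $c\neq\pm1$. Conjugating $g$ by $\gamma$ multiplies $\Psi(g,g')$ by $c$ and $\Psi(g',g)$ by $c^{-1}$. Hence $\Psi=0$.

Since $\gamma$ is central in $\Gal(L/\Q)$, restriction to $G_L$ is injective on $\rH^1(\Z_S,M_\fk)$ and on $\rH^1_c(\Z_S,M^*_\fk)\subset\rH^1(\Z_S,M^*_\fk)$. By absolute irreducibility, the vectors $(x_i(g))_i$ with $g\in G_L$ then span $M_\fk^s$. So every $y_i$ vanishes on $G_L$ and is torsion. This contradiction proves the claim.

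\emph{Step 2.} Fix $d$ and take $b\gg d$. Choose $a(a+1)$ primes $\ell_j\equiv1\pmod{p^b}$ whose maps $\beta_{\ell_j}$ form a basis. Let $G$ be the product of the quotients of order $p^b$ of the groups $(\Z/\ell_j)^\times$, and let $J\subset R[G]$ be the augmentation ideal. The cohomology of $\Tc\otimes\Z_p[G]$, localized at $(p)$, is represented by a matrix $B$ over $R[G]$ lifting $B_0$. Modulo $(p,J^2)$, the linear coefficients of $B$ are the Bockstein maps $\pm\beta_{\ell_j}$. The entries $y_{ij}$ of $B-B_0$ are therefore coordinates:
\[
R[G]/(p^d,J^d)\cong R[y_{ij}]/(p^d,(y_{ij})^d).
\]
The Euler system provides a vector in $\ker B$ which reduces modulo $J$ to a unit multiple of $z^{(S)}$. Over $R[y_{ij}]$, the maximal minors of the generic matrix $B_0+(y_{ij})$ are coprime, so their vector generates its kernel. By the Artin--Rees lemma, our vector is congruent to a multiple of that one modulo $(p,y_{ij})^{d-d_0}$, with $d_0$ independent of $d$. Now set $y_{ij}=0$ and let $d\to\infty$.
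\end{proof}

\subsection{Descent computations}

Let $\psi$ be a character of $\Gamma$ of finite order. Put $T'=T_f\otimes\chi\psi$, a module over $\Z_p[\psi]$, and assume that $S$ contains the primes ramified for $\chi$. Suppose that $\rH^2(\Z_S,T')$ is finite. Then $\rH^1(\Z_S,T')$ is free of rank one, say with basis $x$. Since determinants commute with base change, the specialization of $z^{(S)}$ generates $\psi(\lambda_{f\otimes\chi})\,\mathrm{Fitt}(\rH^2(\Z_S,T'))\,x$. Pair it with a class $c\in\Hf(\Q_p,T_f\otimes\chi\psi^{-1})$. The reciprocity law \cite[Thm.~12.5(1)]{Kat} gives
\begin{equation}\label{eq:descent}
\ord\psi(\lambda_{f\otimes\chi})+\ord\mathrm{Fitt}\,\rH^2(\Z_S,T')+\ord\langle x,c\rangle
=\ord\frac{L^S(f\otimes\chi\psi^{-1},1)}{\Omega_{f,\chi}}+\ord\log_{f,\chi}(c)+C_\psi,
\end{equation}
where $C_\psi$ depends only on $\psi$, and $C_1=0$.

\begin{prop}\label{prop:rank0}
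If the Bloch--Kato Selmer group $\Sel(\Q,A_f\otimes\chi)$ is zero, then
\[
\ord\bigl(L(f\otimes\chi,1)/\Omega_{f,\chi}\bigr)=t(f,\chi)+\ord\lambda_{f\otimes\chi}(1)\in\Z\cup\{\infty\},
\]
where $\lambda(1)$ denotes the value at the trivial character.
\end{prop}

\begin{proof}
Take $\psi=1$. Poitou--Tate duality gives $\rH^2(\Z_S,T')\cong\bigoplus_{\ell\in S}\rH^0(\Q_\ell,A_f\otimes\chi)^\vee$, and shows that $x$ generates $\rH^1(\Q_p,T')/\Hf(\Q_p,T')$. Apply \eqref{eq:descent} with $c$ a generator of $\Hf(\Q_p,T')$ modulo torsion.
\end{proof}

\section{Kolyvagin conjectures}\label{sec:kol}

\subsection{Preliminaries}

In this section $f$ is an eligible newform of level $N$, and $K$ is an imaginary quadratic field of discriminant $-D<-4$ such that:
\begin{itemize}
\item[(H1)] each prime $\ell\mid N$ either splits in $K$, or is ramified in $K$ with $\ell\neq p$, $\ell\,\|\,N$ and $a_\ell=-1$;
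\item[(H2)] $\bar\rho|_{G_K}$ is absolutely irreducible.
\end{itemize}
By (H1), $X_0(N)$ carries Heegner points, and $f$ has root number $-1$ over $K$. The parity theorem \cite[Thm.~B]{Nek3}, applied to $f$ and $f\otimes\chi_K$, shows that $\Sel(K,A_f)$ has odd corank. By (H2), $\bar\rho$ has no invariants over any ring class field $K[c]$.

Write $T=T_f$, $W_j=W_j^+=T/p^jT$ and $W_j^-=W_j\otimes\chi_K$, so that $\rH^1(K,W_j)=\rH^1(\Q,W_j^+)\oplus\rH^1(\Q,W_j^-)$. Put $U=\mathrm{ad}^0T$ and $U^*=U(1)$, and let $U_j$, $U_j^*$ be their reductions modulo $p^j$. We also fix a prime $q_0\nmid Np$, split in $K$, with $q_0\equiv2\pmod3$. Adding it to the level removes the elliptic points of order $3$.

\subsubsection{Auxiliary primes}

\begin{lemma}\label{lem:cheb}
There is a constant $a$ with the following property. Let $m\geq1$, and let $\cS^\pm\subset\rH^1(\Q,W_m^\pm)$, $\cA\subset\rH^1(\Q,U_m)$ and $\cA^*\subset\rH^1(\Q,U_m^*)$ be finite subgroups. Then the image of $G_{K(W_m)}$ in
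\[
\Hom(\cS^+,W_m^+)\oplus\Hom(\cS^-,W_m^-)\oplus\Hom(\cA,U_m)\oplus\Hom(\cA^*,U_m^*)
\]
contains the first two summands and $p^a$ times the last two.
\end{lemma}

\begin{proof}
The group $\bar\rho(G_K)$ contains a nontrivial scalar. Otherwise, by Dickson's classification, it would be dihedral of order prime to $p$ and twice an odd number. Its determinant would then be $\{\pm1\}$, which forces $p=3$; but $\mathrm{GL}_2(\F_3)$ has no such subgroup. So some element of $G_K$ acts on $T$ by a root of unity $\zeta\neq1$. It acts on $U$ by $1$ and on $U^*$ by $\zeta^2$. Together with (H2) and the openness of the image, this shows that the image of $\Z_p[G_\Q]$ in $\End(T)\times\End(T\otimes\chi_K)\times\End(U)\times\End(U^*)$ has finite index and contains the first two factors.

Restriction to $K(W_m)$ is injective on $\rH^1(\Q,W_m^\pm)$, by Sah's lemma. For $U_m$ and $U_m^*$ its kernel has bounded order, since the $p$-adic Lie group $\Gal(K(T)/\Q)$ has finite cohomology with coefficients in $U$ and $U^*$ by Lazard's theorem. Finally, if $B$ is free over $\Z/p^m$ and $\cS$ is killed by $p^m$, any $\End(B)$-submodule of $\Hom(\cS,B)$ equals $\Hom(\cS/\cS_0,B)$, where $\cS_0$ is the common kernel of its elements. The lemma follows.
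\end{proof}

Choose a basis of $T$ in which a complex conjugation $\tau$ is $\mathrm{diag}(1,-1)$. For some $u_0\neq1$ in $1+p\Z_p$, there are elements of $G_K$ acting as $\mathrm{diag}(1,u_0)$ and $\mathrm{diag}(u_0,1)$. Multiply them by $\tau$ and raise to the power $p^a$. For $\epsilon=\pm1$ this gives $\sigma_\epsilon\notin G_K$ with eigenvalues $\epsilon$ and $\epsilon u$, where $u=-u_0^{p^a}$ is congruent to $-1$ modulo $p$ and is not a root of unity.

Call a prime $q\nmid Np$ \emph{$m$-admissible of sign $\epsilon_q$} if it is inert in $K$ and
\[
q\equiv u,\qquad a_q\equiv\epsilon_q(1+u)\pmod{p^m}.
\]
A given prime is $m$-admissible for only finitely many $m$. For $j\leq m$, each of $W_j^{\epsilon_q}$, $U_j$, $U_j^*$ is, as a $G_{\Q_q}$-module, a sum of modules $\Z/p^j(i)$ in which $i=0$ and $i=1$ occur once each. We write
\[
\loc_q(c)\in\rH^1(\Q_q,\Z/p^j)\cong\Z/p^j,\qquad\partial_q(c)\in\rH^1(\Q_q,\Z/p^j(1))\cong\Z/p^j
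\]
for the corresponding components of a class $c$. The Tate pairing matches $\loc_q$ with $\partial_q$, and $\partial_q$ kills unramified classes. The remaining summands of $U_j$ and $U^*_j$ have cohomology of bounded order. On $\rH^1(K,W_j)$, we define $\loc_q$ and $\partial_q$ through the summand of sign $\epsilon_q$.

\begin{cor}\label{cor:cheb}
Given $\epsilon$ and groups as in Lemma~\ref{lem:cheb}, there are infinitely many $m$-admissible $q$ of sign $\epsilon$ for which $\loc_q$ is any prescribed homomorphism on $\cS^\epsilon$, and $p^a$ times any prescribed homomorphisms on $\cA$ and $\cA^*$. Likewise, there are infinitely many Kolyvagin primes $\ell$ with $I_\ell\subset p^m\Z_p$ and with prescribed unramified localizations on both $\cS^+$ and $\cS^-$.
\end{cor}

\begin{proof}
Apply Chebotarev's theorem to $h\sigma_\epsilon$ or $h\tau$, with $h\in G_{K(W_m)}$. We have $c(h\sigma_\epsilon)=c(h)+c(\sigma_\epsilon)$. The contribution of $c(\sigma_\epsilon)$ to $\loc_q$ is $p^a$ times a homomorphism, because $\sigma_\epsilon$ is a $p^a$-th power.
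\end{proof}

\subsubsection{Local conditions}
Only finitely many inertial types have conductor dividing the $p$-part of $N$. So there is a finite extension $F_0/\Q_p$ over which all the Jacobians and newforms of this section become semistable. A class with coefficients in $W_j$, resp.\ $U_j$, defines an extension of $\Z/p^j$, resp.\ $W_j$, by $W_j$. At a place above $p$, call the class \emph{geometric} if this extension is a subquotient of a lattice in a representation with Hodge--Tate weights in $\{0,1\}$ that becomes semistable over $F_0$. At other places, call every class geometric.

\begin{lemma}\label{lem:local}
Let $F$ be a nonarchimedean completion of $\Q$ or $K$, let $B\in\{T,U\}$, and let $k\geq1$. For $j$ large, every geometric class in $\rH^1(F,B/p^j)$ reduces modulo $p^k$ into the image of $\Hf(F,B)$.
\end{lemma}

\begin{proof}
The geometric classes form an inverse system of finite sets, so it is enough to show that its limit lies in $\Hf(F,B)$. By the main theorem of \cite{Liu}, a $\Z_p$-representation is semistable if all its reductions are subquotients of lattices in semistable representations with weights in a fixed interval. So at $p$ the limit lies in $\rH^1_{\rm g}$. By purity of the Weil--Deligne representations of $f$, we have $\rH^1_{\rm g}=\Hf$ at $p$, and $\rH^1=\Hf$ away from $p$.
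\end{proof}

\subsubsection{Selmer groups}
Fix $k\leq m$ and put $R=\Z/p^k$. Let $r$ be a squarefree product of Kolyvagin primes with $I_r\subset p^k\Z_p$, where we allow $r=1$. Let $n$ be a squarefree product of $m$-admissible primes, prime to $r$; we call $n$ \emph{even} or \emph{odd} according to the parity of $\nu(n)$. Define $\cS(r,n)\subset\rH^1(K,W_k)$ by the following local conditions:
\begin{itemize}
\item at $\ell\mid r$, the transverse condition;
\item at $q\mid n$, the condition $\loc_q=0$ in sign $\epsilon_q$, and the unramified condition in sign $-\epsilon_q$;
\item at all other places $v$, the image of $\Hf(K_v,T)$.
\end{itemize}
At $q\mid n$ the condition equals $\rH^1(K_q,W'_k)\cong K_q^\times/p^k$, where $W_k'$ is the line on which $\Fr_q$ acts by $\epsilon_qq$; under this isomorphism $\partial_q$ is the valuation. All the conditions are self-dual and cartesian. In particular, $\cS(r,n)[p]$ is the Selmer group for $k=1$.

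\begin{lemma}\label{lem:sel}
\begin{itemize}
\item[(a)] For an admissible $q\nmid rn$, there is $b$ with $\loc_q\cS(r,n)=p^bR$ and $\partial_q\cS(r,nq)=p^{k-b}R$. The two maps have the same kernel.
\item[(b)] Let $k=1$. Adding a prime $\ell$ to $r$ lowers $\dim\cS(r,n)^\pm$ by one if this space has nonzero localization at $\ell$, and raises it by one otherwise.
\item[(c)] $\cS(r,n)\cong R^e\oplus M(r,n)\oplus M(r,n)$, with $e=1$ for $n$ even and $e=0$ for $n$ odd.
\end{itemize}
\end{lemma}

\begin{proof}
By global duality, the classes satisfying all conditions away from $q$ map under $(\loc_q,\partial_q)$ onto a submodule $\mathcal L\subset R^2$ which is its own annihilator for the form $xy'+x'y$. For $(x,y),(x',y')\in\mathcal L$ we have $xy=x'y'=0$. One of $x,x'$ divides the other, so $xy'=x'y=0$. Hence $(x,0)\in\mathcal L$, and $\mathcal L=p^bR\oplus p^{k-b}R$. This proves (a). The same argument in each sign proves (b). The decomposition in (c), for some $e\in\{0,1\}$, is \cite[Thm.~1.4.2]{How1}. We have $e=1$ for $r=n=1$, because $\Sel(K,A_f)$ has odd corank. The general case follows from (a) and (b).
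\end{proof}

\subsection{Level raising}

\subsubsection{Multiplicity one up to a bounded error}
Let $n^+,n^-$ be coprime squarefree products of $m$-admissible primes. Let $X(n^+,n^-)$ be the Shimura curve (for $n^-$ even) or Shimura set (for $n^-$ odd) of discriminant $n^-$ and Eichler level $Nq_0n^+$. Take the Tate module of its Jacobian, resp.\ its module of $\Z_p$-divisors, and localize at the maximal ideal $\fm$ attached to $\bar\rho$ in the algebra of good Hecke operators. Let $H(n^+,n^-)$ be the summand on which the Atkin--Lehner involutions act by
\[
w_{q_0}=1,\qquad w_q=-\epsilon_q\quad(q\mid n^+),\qquad w_q=\epsilon_q\quad(q\mid n^-).
\]
The $q$-new forms occurring in it have $a_q=\epsilon_q$. It carries a perfect pairing; in the definite case this is because the weights are prime to $p$, thanks to $q_0$.

Let $I$ be the ideal generated by $p^m$ and the $T_\ell-a_\ell$. By Chebotarev's theorem, it does not change when finitely many $\ell$ are omitted. Define $Q(n^+,n^-)$ by
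\[
H(n^+,n^-)/I=Q(n^+,n^-)\quad(n^-\text{ odd}),\qquad H(n^+,n^-)/I\cong W_m\otimes Q(n^+,n^-)\quad(n^-\text{ even}).
\]
The second decomposition holds because, by the Eichler--Shimura relation, $G_\Q$ acts through the Cayley--Hamilton algebra of $W_m$, which is $\End(W_m)$ \cite[Thm.~2.22]{Che}.

We use the following standard descriptions of the reduction at an admissible prime $q\nmid n^+n^-$ of sign $\epsilon$ (see \cite{Rib2}, \cite{Buz}, \cite[\S\S5, 8, 9]{BD}).
\begin{itemize}
\item[(G1)] Let $n^-$ be even. The supersingular points of $X(n^+,n^-)$ modulo $q$ form the set $X(n^+,n^-q)$, with Frobenius acting as $w_q$. The reduction of $X(n^+q,n^-)$ consists of two copies of $X(n^+,n^-)$ crossing at these points. Hence $H(n^+q,n^-)$ has a filtration with graded pieces $H(n^+,n^-q)(1)$, $H(n^+,n^-)$, $H(n^+,n^-q)$. Frobenius acts on the bottom and top pieces by $\epsilon q$ and $\epsilon$, and monodromy maps the top isomorphically onto the bottom.
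\item[(G2)] Let $n^-$ be odd. The curve $X(n^+,n^-q)$ is totally degenerate at $q$. Its dual graph has vertices $X(n^+,n^-)\times\Z/2$ and edges $X(n^+q,n^-)$. Hence $H(n^+,n^-q)$ is an extension of $Y$ by $Y^\vee(1)$, where $Y$ is the saturated $q$-new submodule of $H(n^+q,n^-)$ and $Y^\vee$ is its $\Z_p$-dual. Frobenius acts on $Y$ by $\epsilon$. The monodromy map $Y\to Y^\vee$ is given by the pairing, and its cokernel is the relevant part $\Phi$ of the component group. The Laplacian of the graph gives $\Phi\cong H(n^+,n^-)/(T_q-\epsilon(q+1))$.
\end{itemize}

\begin{lemma}[Ihara's lemma]\label{lem:ihara}
The map $\pi_{1*}-\epsilon\pi_{2*}:H(n^+q,n^-)\to H(n^+,n^-)$ formed from the two degeneracy maps is surjective.
\end{lemma}

\begin{proof}
For modular curves \cite{Rib1} and for Shimura sets \cite[Lem.~2]{DT}, the two pullbacks at any good prime are jointly injective modulo $p$ after localization at $\fm$. This settles the cases $n^-=1$ and $n^-$ odd. In the remaining case we reduce to Shimura sets (cf.~\cite{MS}). Pick $q_1\mid n^-$. By (G2), the toric parts $Y^\vee(1)$ at $q_1$ are quotients of modules of divisors on Shimura sets, compatibly with the degeneracy maps at $q$. So our map is surjective on toric parts, and $\Fr_{q_1}$ acts on its cokernel as a scalar. A nonzero cokernel would have $W_1$ as a quotient, and $\Fr_{q_1}$ is not scalar on $W_1$.
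\end{proof}

\begin{prop}\label{prop:mult}
All the groups $Q(n^+,n^-)$ are isomorphic to $\Z/p^m\oplus Q'$, where $Q'$ is killed by a power $p^{c_0}$ independent of $m$, $n^+$ and $n^-$. In particular, two surjections $Q(n^+,n^-)\to\Z/p^j$ agree up to a unit modulo $p^{j-c_0}$.
\end{prop}

\begin{proof}
Put $H=H(1,1)$. The dual of $Q(1,1)$ is $\Hom_{G_\Q}(H,W_m)$. It contains $\Hom_{G_\Q}(H,T)/p^m\cong\Z/p^m$, and the quotient embeds in the finite group $\rH^1(\Z[1/Nq_0p],\Hom(H,T))_{\rm tors}$. This proves the claim for $Q(1,1)$.

Let $n^-$ be odd. In (G2), $Y^\vee(1)$ is the $\epsilon q$-eigenspace of a Frobenius element, and monodromy vanishes modulo $I$ because $W_m$ is unramified at $q$. Thus
\begin{equation}\label{eq:first}
Q(n^+,n^-q)\cong Y^\vee/I=\Phi/I\cong Q(n^+,n^-).
\end{equation}

Let $n^-$ be even. We construct surjections
\begin{equation}\label{eq:second}
Q(n^+,n^-)\twoheadrightarrow Q(n^+q,n^-)\twoheadrightarrow Q(n^+,n^-q)\overset{\gamma}{\twoheadrightarrow}Q(n^+,n^-).
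\end{equation}
They must then be isomorphisms, which completes the proof. The first is Mazur's principle. In (G1) the bottom piece is the image of monodromy, so it dies modulo $I$, and the $\epsilon q$-eigenspace of $H(n^+q,n^-)/I$ comes from the middle piece. The second is the projection of the $\epsilon$-eigenspace to the top piece. The map $\gamma$ sends a supersingular divisor to its class in $J(\F_{q^2})\otimes\Z_p=T_pJ/(\Fr_q^2-1)$, and then to the quotient by $(I,\Fr_q-\epsilon)$. Here $J$ is the Jacobian of $X=X(n^+,n^-)$.

The surjectivity of $\gamma$ is Ihara's argument. If it fails, there is a geometrically nontrivial $\Z/p$-torsor $Z$ on $X_{\F_{q^2}}$, with class in the dual of $H(n^+,n^-)/\fm$, in which all supersingular points split. Moreover there is an isomorphism $\vartheta:F^*Z\to\epsilon Z$ over $\overline\F_q$, where $F$ is the $q$-Frobenius. On the two components of $X(n^+q,n^-)_{\overline\F_q}$, the pair $(\pi_1,\pi_2)$ is $(1,F)$ and $(F,1)$. So $\vartheta$ identifies $\pi_1^*Z$ with $\epsilon\pi_2^*Z$ on each component. At a node, the two identifications differ by the fibre of $\vartheta\circ F^*\vartheta:F^{2*}Z\to Z$. This map differs by a constant from the Frobenius of $Z$, which is trivial at every node. After adjusting by that constant, the identifications glue. Hence $\pi_1^*Z\cong\epsilon\pi_2^*Z$, which contradicts Lemma~\ref{lem:ihara}.
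\end{proof}

\subsubsection{Heegner classes and toric periods}
Fix $k$ and $r$ as above, and let $m$ be large in terms of both. For each $n$ choose a surjection $\varphi_n:Q(1,n)\to\Z/p^m$, with $\varphi_1$ induced by $\varphi_f\circ(\pi_{1*}+\pi_{2*})$. Let $x_n(c)$ be a compatible system of CM points of conductor $c$ on $X(1,n)$. For $r'\mid r$, form Kolyvagin's divisor
\[
y_n(r')=\sum_s s\prod_{\ell\mid r'}D_\ell\cdot x_n(r'),\qquad D_\ell=\sum_{i=1}^{\ell}i\sigma_\ell^i,
\]
where $\sigma_\ell$ generates $\Gal(K[r']/K[r'/\ell])$ and $s$ runs over lifts of the elements of $\Gal(K[1]/K)$.

For $n$ odd, put $\cP(r',n)=\varphi_n(y_n(r'))\in R$. For $n$ even, $y_n(r')$ defines a point of the Jacobian after localization at $\fm$. By the trace relations, the image of its Kummer class in $\rH^1(K[r'],W_k)$ is Galois invariant, so it descends uniquely to a class $\kappa(r',n)\in\rH^1(K,W_k)$.

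Up to units, these elements do not depend on the choices. Indeed, the CM points of a given conductor are permuted transitively by the class group and the Atkin--Lehner involutions, and the latter change $\varphi_n$ modulo $p^k$ by a unit, by Proposition~\ref{prop:mult}. Since $q_0$ splits, $\pi_1x_1(r')$ and $\pi_2x_1(r')$ are Galois conjugate. Hence $\kappa(r',1)$ is twice the usual derived class $\kappa_{r'}$ modulo $p^k$.

\begin{prop}\label{prop:rec}
Let $n$ be even and $r'\mid r$.
\begin{itemize}
\item[(a)] $\kappa(r',n)\in\cS(r',n)$.
\item[(b)] Up to units, $\loc_q\kappa(r',n)=\cP(r',nq)$ for admissible $q\nmid n$, and $\partial_q\kappa(r',n)=\cP(r',n/q)$ for $q\mid n$.
\item[(c)] For $\ell\mid r'$, the localizations of $\kappa(r',n)$ and $\kappa(r'/\ell,n)$ at $\ell$ have the same order.
\end{itemize}
\end{prop}

\begin{proof}
Write $\kappa=\kappa(r',n)$, and let $J$ be the Jacobian of $X(1,n)$. Clearly $\kappa$ is unramified outside $Nq_0pr'n$.

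\emph{Admissible primes.} Such a prime $q$ splits completely in $K[r']/K$, so $\kappa$ is locally the Kummer class of $y_n(r')$. If $q\mid n$, the $q$-adic uniformization shows that this class comes from $Y^\vee(1)$, hence from $W'_k$, and that its valuation is the image of $y_n(r')$ in $\Phi$. The CM points on $X(1,n)$ specialize to CM points of the Shimura sets in (G1) and (G2), compatibly with the action of the class group (\cite[\S\S8, 9]{BD}, \cite[Thm.~2.1]{Zh1}). The isomorphisms \eqref{eq:first} and $\gamma$ match the chosen surjections up to units modulo $p^k$, by Proposition~\ref{prop:mult}. This proves (b), and (a) at $q$.

\emph{Places $v\mid Nq_0p$.} By Lemma~\ref{lem:local}, it suffices to show that $\kappa$ is, locally at $v$, the image of a point of $J(K_v)\otimes\Z_p$. This is clear if $v$ is not split over $\Q$, since its local degree in $K[r']$ is then at most $2$.

Let $v$ be split, and let $\pi$ generate a power of $v$. The commutator subgroup of $\bar\rho(G_K)$ is not a $p$-group, so some element of $G_{K(\mu_{p^\infty})}$ has residual trace different from $2$. Also, $\pi/\bar\pi$ is not a root of unity, so its $p$-power roots generate an infinite extension of $K(\mu_{p^\infty},W_1)$. By Chebotarev's theorem there are therefore split primes $\ell'$ with $a_{\ell'}\not\equiv2\pmod p$ for which the residue degree of $v$ in $K[\ell']$ is divisible by any given power of $p$. Choose $\ell'$ so that the primes above $v$ have local degree prime to $p$ in $K[r'\ell']/K[\ell']$. The divisor $\prod_{\ell\mid r'}D_\ell\cdot x_n(r'\ell')$ yields a class over $K[\ell']$, which is then a local Kummer class at each prime above $v$. The same follows for its corestriction to $K$, which is $(a_{\ell'}-2)\kappa$.

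\emph{Primes $\ell\mid r'$.} This is the usual cocycle computation (cf.~\cite{Nek1}). Put $L=K[r']$ and $F=K[r'/\ell]$. Let $y$ on $G_L$ and $x$ on $G_F$ be $W_m$-valued Kummer cocycles, for $y_n(r')$ with $D_\ell$ omitted and for $y_n(r'/\ell)$ respectively. Both are unramified at $\ell$. Lift $\sigma_\ell$ to an inertia element $\sigma$. The trace relation gives $\sum_{i=0}^{\ell}\sigma^iy=a_\ell x+\mathrm d\alpha$ on $G_L$, for some $\alpha\in W_m$.

Represent $\kappa|_{G_F}$ by the cocycle $z$ that extends $\sum_ii\sigma^iy$ modulo $p^k$. On a decomposition group of $L$ at $\ell$ we have $z=\binom{\ell+1}2y=0$, so $\kappa$ is transverse. Applying $\sigma-1$ to $z|_{G_L}$ gives $z(\sigma)=-\alpha$. Evaluating the trace relation at a Frobenius element $g\in G_L$, which acts on $T$ as $\Fr_\ell^2$, gives
\[
(\ell+1)y(g)-a_\ell x(g)=(g-1)\alpha.
\]
The congruence relation for CM points says that $y(g)=\Fr_\ell\,x(g)+(g-1)\beta$ for some $\beta\in W_m$. On $T$ we have $(\ell+1)\Fr_\ell-a_\ell=(g-1)(a_\ell-\Fr_\ell)$. Thus $g-1$ kills $(a_\ell-\Fr_\ell)x(g)+(\ell+1)\beta-\alpha$. For $m$ large, the kernel of $g-1$ on $W_m$ lies in $p^kW_m$. Hence $z(\sigma)=\Fr_\ell\,x(g)$ in $W_k$, which proves (c).
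\end{proof}

\subsection{Rigidity}

\begin{thm}\label{thm:rigid}
There is $\delta\in\{0,\dots,k\}$ such that, for all $r'\mid r$ and all $n$,
\[
R\cdot\kappa(r',n)=p^{\delta+\len M(r',n)}\cS(r',n)\quad(n\text{ even}),\qquad
R\cdot\cP(r',n)=p^{\delta+\len M(r',n)}R\quad(n\text{ odd}).
\]
\end{thm}

\begin{proof}
In Steps 1--3, which are modelled on \cite{How2}, we fix $r'$ and drop it from the notation. Put $h(n)=\len M(n)$, and call $n$ \emph{core} if $h(n)=0$.

\emph{Step 1.} For $n$ odd, $\cP(n)$ kills $\cS(n)$. Indeed, given $y\in\cS(n)^\pm$, choose $q$ with $\loc_q$ injective on $Ry$. Global reciprocity for $y$ and $\kappa(nq)$ gives $\cP(n)\loc_q(y)=0$.

Let $n$ be even. Write $\cS(n)=Rx\oplus C$, with both summands stable under $\tau$ and $Rx$ free. Every homomorphism $\cS(n)\to R$ supported on one sign is some $\loc_q$. Then $\loc_q\kappa(n)$, a unit multiple of $\cP(nq)$, kills $\ker(\loc_q)\subset\cS(nq)$. Using the homomorphisms that kill $x$, we get $\kappa(n)\in Rx$, say $R\kappa(n)=p^{i(n)}Rx$ with $i(n)\leq k$. Using the projection to $Rx$, we get $p^{i(n)}C=0$. So $R\kappa(n)=p^{i(n)}\cS(n)$. For $n$ odd, define $i(n)\leq k$ by $R\cP(n)=p^{i(n)}R$.

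\emph{Step 2.} Suppose that $n$ is even, that $n'$ differs from $n$ by one prime $q$, and that $\cS(n)$ has image $p^bR$ under $\loc_q$ or $\partial_q$, whichever applies. Lemma~\ref{lem:sel}(a) and Proposition~\ref{prop:rec}(b) give
\begin{equation}\label{eq:edge}
h(n')=h(n)+b,\qquad i(n')=\min\{k,i(n)+b\}.
\end{equation}
Starting from any $n$, add primes one at a time. At an even stage take $\loc_q$ to be the projection to $Rx$, so that $b=0$. At an odd stage with $\cS\neq0$, take $\loc_q$ nonzero on $\cS[p]$. Each step lowers $\dim\cS[p]$, so we reach an odd core $n_1$. By \eqref{eq:edge}, $i(n)=\min\{k,i(n_1)+h(n)\}$.

\emph{Step 3.} We show that $i(n_1)=i(n_2)$ for odd cores $n_1,n_2$, by induction on the number of primes dividing exactly one of them. Each prime of sign $\epsilon$ changes the parity of $\dim\cS^\epsilon[p]$. So if $n_1\neq n_2$, there are two such primes $q_1,q_2$ of the same sign $\epsilon$. Let $n_j'$ be obtained from $n_j$ by adding or removing $q_j$. Then $\cS(n_j')$ is free of rank one and has sign $\epsilon$. Choose a new $q$ of sign $\epsilon$ with $\loc_q$ nonzero on both $\cS(n_1')[p]$ and $\cS(n_2')[p]$. By \eqref{eq:edge}, the $n_j'q$ are odd cores with $i(n_j'q)=i(n_j)$, and they differ in two fewer primes. This proves the theorem with a constant $\delta(r')$.

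\emph{Step 4.} Let $r'\ell\mid r$. Consider the subgroup of $\cS(r',n)[p]$ of classes that vanish at $\ell$. Adding to $n$ a prime $q$ with $\loc_q$ nonzero on this subgroup lowers its dimension, by global reciprocity. So we can make it zero. If $n$ is then odd, add one more prime, with $\loc_q$ nonzero on the (nonzero) mod $p$ Selmer group relaxed at $\ell$. By reciprocity the subgroup remains zero.

Now $n$ is even. Each of $\cS(r',n)[p]$ and $\cS(r'\ell,n)[p]$ has odd dimension and injects into a two-dimensional local condition at $\ell$. So both Selmer groups are free of rank one and inject at $\ell$. Proposition~\ref{prop:rec}(c) gives $\delta(r')=\delta(r'\ell)$.
\end{proof}

\subsection{Lifting to characteristic zero}

From now on $m$ varies, and $O(1)$ denotes a quantity bounded independently of $m$.

\begin{prop}\label{prop:lift}
For infinitely many $m$, there are an odd product $n$ of $m$-admissible primes and an eligible newform $g$ of level $Nn$ with the following properties:
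\begin{itemize}
\item[(a)] $\nu(n)=O(1)$, at least two primes of $n$ have sign $-1$, and $\cS(1,n)=0$;
\item[(b)] $a_q(g)=\epsilon_q$ for $q\mid n$, and $T_g\cong T_f$ modulo $p^{m-O(1)}$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: choice of $n$.} For each $m$, start with two primes of sign $-1$, and add primes with $\loc_q\neq0$ on $\cS(1,n)[p]$ until (a) holds.

For $j\leq m$, let $\cA_j(n)\subset\rH^1(\Q,U_j)$ be defined by $\loc_q=0$ at $q\mid n$ and by the image of $\Hf(\Q_\ell,U)$ at the other primes. Let $\cA_j^*(n)\subset\rH^1(\Q,U_j^*)$ be the dual Selmer group. The following facts hold with bounds depending on $\nu(n)$, but not on $j$ or $m$. Both groups have $O(1)$ generators. The maps $\cA_j(n)\to\cA_m(n)[p^j]$ and $\cA^*_j(n)\to\cA^*_m(n)[p^j]$ have kernels and cokernels of length $O(1)$. Finally, $\len\cA_j(n)=\len\cA_j^*(n)+O(1)$ by Wiles's formula, in which $p$ contributes $j$, the infinite place contributes $-j$, and the remaining terms are $O(1)$.

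Pass to a subsequence of $m$ along which each elementary divisor of $\cA_m(n)$ and $\cA_m^*(n)$ is constant or tends to infinity. By the facts above, the two groups have the same number $s(n)$ of unbounded elementary divisors. For each $j$ and all large $m$, both $\cA_j(n)$ and $\cA_j^*(n)$ have length $s(n)j+O(1)$.

Suppose that $s(n)>0$. By Corollary~\ref{cor:cheb}, for each $m$ we can choose $q$ so that $\loc_q$ has bounded kernel on a cyclic subgroup of maximal order of $\cA_m(n)$. Then $\loc_q\cA_j(n)$ has length $j-O(1)$, and so
\[
\len\cA_j(nq)=\len\cA_j(n)-j+\len\partial_q\cA_j(nq)+O(1).
\]
On $\cA_m^*(n)$ we may impose either of two conditions, passing again to a subsequence.
\begin{itemize}
\item If we impose the same condition as on $\cA_m(n)$, global reciprocity bounds $\partial_q\cA_j(nq)$, and $s(nq)=s(n)-1$.
\item If we impose $\loc_q=0$, then $\len\cA^*_j(nq)\geq\len\cA_j^*(n)-O(1)$. Together with the displayed formula this gives $s(nq)=s(n)$.
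\end{itemize}
Use one prime of the second kind if $s(n)$ is odd, followed by $s(n)$ primes of the first kind. This achieves $s=0$ with an even number of new primes.

The sign of each new prime, and its effect on $\cS(1,n)[p]$, can be prescribed independently. The first prime of each pair makes this group one-dimensional, and we choose the second to kill it again. So (a) still holds.

\emph{Step 2: the cotangent module.} Let $\TT$ be the $\Z_p$-algebra generated by the good Hecke operators on $H(1,n)$. It is local, reduced, finite and flat. By Proposition~\ref{prop:mult} there is a homomorphism $\theta:\TT\to\Z/p^m$ with $T_\ell\mapsto a_\ell$. By \cite{Car}, there is a representation $G_\Q\to\mathrm{GL}_2(\TT)$ whose traces generate $\TT$ and which specializes to $W_m$ under $\theta$. Put $\Omega=\Omega_{\TT/\Z_p}\otimes_\theta\Z/p^m$. Derivations give first order deformations, hence injections
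\[
\Hom(\Omega,\Z/p^j)\hookrightarrow\rH^1(\Z[1/Nq_0pn],U_j).
\]
In particular $\Omega$ has $O(1)$ generators. The classes obtained are geometric. They also satisfy $\loc_q=0$ for $q\mid n$, because at $q$ the representation over $\TT$ is triangular with constant diagonal.

Suppose that the exponent of $\Omega$ were unbounded, and fix $j$. For suitable large $m$, take a surjection of $\Omega$ onto a large cyclic group and reduce it modulo $p^j$. By Lemma~\ref{lem:local}, this gives an element of order $p^j$ in $\cA_j(n)$. For $j$ large this contradicts $s(n)=0$. So $c=\len\Omega$ is $O(1)$.

\emph{Step 3: Newton's method.} Let $m>2c$, and write $\TT=\Z_p[x_1,\dots,x_d]/\mathfrak b$ with $\theta(x_i)=0$. There are $F_1,\dots,F_d\in\mathfrak b$ whose Jacobian determinant at $0$ has valuation $c$, and $F_i(0)\equiv0\pmod{p^m}$. By Hensel's lemma they have a common zero $\alpha\in p^{m-c}\Z_p^d$. Write $F_i=\sum_jG_{ij}\cdot(x_j-\alpha_j)$ and put $e=\det(G_{ij})$. In $\TT$, the element $e$ kills every $x_j-\alpha_j$. It is nonzero, because $\theta(e)$ has valuation $c$. So $e\TT$ is a nonzero torsion-free quotient of $\TT/(x-\alpha)$, and hence $\TT/(x-\alpha)=\Z_p$.

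This system of eigenvalues is congruent to $\theta$ modulo $p^{m-c}$. It belongs to a newform $g$ of level $N'n$, with $N'\mid Nq_0$ and $a_q(g)=\epsilon_q$ for $q\mid n$. For $m$ large we have $q_0\nmid N'$, since $a_{q_0}(f)\neq\pm(q_0+1)$. If $N'\neq N$, then $g$ occurs at least twice in $H(1,n)$, and $Q(1,n)$ surjects onto $(\Z/p^{m-c})^2$. This contradicts Proposition~\ref{prop:mult} for $m$ large. Finally, $g$ has no complex multiplication, being Steinberg at the primes of $n$.
\end{proof}

\subsection{Descent computations}

Let $m$, $n$, $g$ be as in Proposition~\ref{prop:lift}, with $m$ large.

\begin{prop}\label{prop:transfer}
Let $\chi\in\{1,\chi_K\}$. Then:
\begin{itemize}
\item[(a)] $\Sel(\Q,A_g\otimes\chi)=0$;
\item[(b)] $t_\ell(g,\chi)=t_\ell(f,\chi)$ for all $\ell\nmid n$;
\item[(c)] $\lambda_{g\otimes\chi}\in\Lambda^\times$ if and only if $\lambda_{f\otimes\chi}\in\Lambda^\times$.
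\end{itemize}
\end{prop}

\begin{proof}
(a) The mod $p$ local conditions of $g$ are contained in those defining $\cS(1,n)[p]$. This follows from Lemma~\ref{lem:local} at $v\mid Np$, and from the $q$-adic uniformization at $q\mid n$.

(b) Write $\equiv$ for congruence modulo $p^{m-O(1)}$. Put $g^\sharp=g(z)+q_0g(q_0z)$. Let $f^\sharp$ be obtained from $f$ by the same operation, followed by $F\mapsto F(z)-\epsilon_qqF(qz)$ for each $q\mid n$. For $h\in\{f,g\}$, the corresponding combination of degeneracy maps gives a map $\varphi_h^\sharp:H(n,1)\to T_h$, under which $\omega_h$ pulls back to the differential of $h^\sharp$. It is surjective by Ihara's lemma. By Proposition~\ref{prop:mult}, the congruence between $T_f$ and $T_g$ can be normalized so that
\begin{equation}\label{eq:cong}
\varphi_f^\sharp\equiv\varphi_g^\sharp.
\end{equation}
Applying Hecke operators gives $a_\ell(f)\equiv a_\ell(g)$ for all $\ell\nmid n$, including $\ell\mid Np$. So the Euler factors $P_\ell$ at $\ell\mid Np$ have the same valuation for $f$ and $g$. The finite groups $\rH^0(\Q_\ell,A_h\otimes\chi)$ also agree.

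It remains to compare the logarithms. With a view to (c), let $\psi$ be a fixed character of $\Gamma$ of finite order, and let $F/\Q_p$ be the extension cut out by $\chi\psi$. For $\xi\in F$ with $|\xi|<1$, let $Z_\xi\in X_0(Nq_0n)(F)$ be the point with Tate parameter $\xi$ in the residue disc of the cusp $\infty$. Then
\[
\log_h\varphi^\sharp_h(Z_\xi-\infty)=\sum_{i\geq1}a_i(h^\sharp)\,\xi^i/i,\qquad a_1(h^\sharp)=1,\quad a_i(h^\sharp)\in\Z_p.
\]
Let $c_h\in\Hf(\Q_p,T_h\otimes\chi\psi^{-1})$ be the twisted corestriction of the Kummer class of this point. Choose $\xi$ with nonzero twisted trace, and multiply it by a large power of $p$, independent of $m$. The linear term then dominates, so $\ord\log_{h,\chi}(c_h)$ is finite and depends neither on $h$ nor on $m$. By \eqref{eq:cong}, $c_f\equiv c_g$.

For $\psi=1$, it follows that $c_f$ and $c_g$ have the same bounded index of divisibility in $\rH^1(\Q_p,T_h\otimes\chi)$ modulo torsion. As $\Hf$ is saturated of rank one, $\log_{f,\chi}$ and $\log_{g,\chi}$ have the same image. This proves (b).

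(c) By Rohrlich's theorem \cite[Thm.~13.5]{Kat}, we can fix $\psi$ with $L(f\otimes\chi\psi^{\pm1},1)\neq0$ and $\psi(u)\neq1$, viewing $\psi$ as a character of $\Z_p^\times$. Apply \eqref{eq:descent} to $f$ and to $g$, with $c=c_h$ and with $S$ the set of primes dividing $NDq_0pn$.

The Euler factor of $f$ at $q\mid n$ is congruent to $(1-\epsilon_qY)(1-\epsilon_qY/q)$, where $Y=\chi\psi^{-1}(q)$. It has bounded valuation, by the choice of $\psi$. For $f$, the group $\rH^2$ is finite by \cite[Thm.~14.2]{Kat}, and the right side of \eqref{eq:descent} is $O(1)$. The three terms on the left are nonnegative, so each is $O(1)$.

As $T_f\equiv T_g$, the groups $\rH^2$ for $f$ and $g$ are therefore isomorphic, and the generators $x$ are congruent up to a unit. So the pairings $\langle x,c_h\rangle$ have the same valuation. Next evaluate \eqref{eq:cong} on the twisted sum of modular symbols in Birch's formula, which lies in $\rH_1(X_0(Nq_0n),\Z_p[\psi])$ after localization at $\fm$. Up to a common Gauss sum, this shows that the twisted $L$-values of $f^\sharp$ and $g^\sharp$, divided by $\Omega_{f,\chi}$ and $\Omega_{g,\chi}$, are congruent up to a unit. The remaining Euler factors at $S$ are congruent and have bounded valuation. So the right sides of \eqref{eq:descent} agree.

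We conclude that $\ord\psi(\lambda_{f\otimes\chi})=\ord\psi(\lambda_{g\otimes\chi})$. By Theorem~\ref{thm:int}, each of the two elements is a unit exactly when this number is zero.
\end{proof}

Let $\varphi:H(1,n)\twoheadrightarrow\Z_p$ be the $g$-eigenfunctional, and put $\cP(g)=\varphi(y_n(1))$.

\begin{prop}\label{prop:period}
$2\ord\cP(g)=t(f,1)+t(f,\chi_K)+\ord\lambda_g(1)+\ord\lambda_{g\otimes\chi_K}(1)$.
\end{prop}

\begin{proof}
For $q\mid n$, let $e_q$ be the largest integer such that $T_g/p^{e_q}$ is unramified at $q$. One of $g$ and $g\otimes\chi_K$ is split multiplicative at $q$ and has Tamagawa exponent $e_q$. The other is nonsplit and has exponent $0$.

For $d\mid n$, consider the saturated $g$-isotypic submodule of $H(n/d,d)$. It has a basis $\xi$ if $d$ is odd, and a basis $x_1,x_2$ if $d$ is even. Let $\eta(d)$ be the valuation of $\langle\xi,\xi\rangle$, resp.\ of $\langle x_1,x_2\rangle$. We claim that
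\begin{equation}\label{eq:RT}
\eta(d)=\eta(dq)+e_q\qquad(dq\mid n).
\end{equation}
In whichever of the two modules is a Tate module, take $x_1,x_2$ to be eigenvectors of a Frobenius element at $q$, with $x_1$ toric. The monodromy operator $\mathcal N$ satisfies $\mathcal Nx_2=p^{e_q}x_1$ up to a unit.

If $d$ is even, use (G1). The vector $x_1$ is primitive in the bottom piece, so it equals $\xi$ up to a unit. Then $x_2$ maps to $p^{e_q}\xi$ in the top piece, and $\langle x_1,x_2\rangle=p^{e_q}\langle\xi,\xi\rangle$ up to a unit. If $d$ is odd, use (G2). Frobenius splits the extension, because $q\not\equiv1\pmod p$. So $x_2$ maps to a primitive vector of $Y$, which we may take to be $\xi$. Then $\langle\xi,\xi\rangle=\langle\mathcal Nx_2,x_2\rangle=p^{e_q}\langle x_1,x_2\rangle$ up to units. This proves \eqref{eq:RT}.

Let $\varphi'$ be a primitive $g$-eigenfunction on the Shimura set of discriminant $n$ and level $N$, with toric period $\cP(\varphi')$. Gross's formula \cite[Thm.~1.2]{CST} states that, up to a power of $2$,
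\[
L(g,1)L(g\otimes\chi_K,1)=\frac{8\pi^2(g,g)}{\sqrt D}\cdot\frac{\cP(\varphi')^2}{\langle\varphi',\varphi'\rangle}.
\]
Write $[\omega_g]=\Omega_g^+\gamma^++\Omega_g^-\gamma^-$ in $\rH^1(X_0(Nn),\mathbb C)$, so that the $\gamma^\pm$ are $p$-primitive. By Riemann's bilinear relation, $8\pi^2(g,g)=\pm2i\,\Omega_g^+\Omega_g^-\langle\gamma^+,\gamma^-\rangle$.

Now apply $\pi_1^*+\pi_2^*$ at $q_0$ to $\varphi'$ and to $\gamma^\pm$. This preserves primitivity, by Ihara's lemma. It multiplies both pairings by the same nonzero number $2(q_0+1+a_{q_0}(g))$, and it doubles the toric period. Hence
\[
\ord\frac{L(g,1)}{\Omega_{g,1}}+\ord\frac{L(g\otimes\chi_K,1)}{\Omega_{g,\chi_K}}=2\ord\cP(g)+\eta(1)-\eta(n)=2\ord\cP(g)+\sum_{q\mid n}e_q.
\]
Evaluate the left side by Propositions~\ref{prop:rank0} and~\ref{prop:transfer}. The $e_q$ cancel, and the result follows.
\end{proof}

\begin{cor}\label{cor:main}
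Suppose that $t(f,1)=t(f,\chi_K)=t$. For every $k$, and every $r\geq1$ with $I_r\subset p^k\Z_p$, there is $d\in\Z_{\geq0}\cup\{\infty\}$ such that $\kappa_r$ modulo $p^k$ generates
\[
p^{\,t+d+\len M(r,1)}\,\cS(r,1),
\]
and such that $d=0$ if and only if $\lambda_f$ and $\lambda_{f\otimes\chi_K}$ are both units.
\end{cor}

\begin{proof}
Take $m$ in Proposition~\ref{prop:lift} large in terms of $k$ and $r$. By Proposition~\ref{prop:mult}, $\cP(1,n)$ is a unit multiple of $\cP(g)$ modulo $p^k$. As $\cS(1,n)=0$, the constant in Theorem~\ref{thm:rigid} is $\delta=\min\{k,\ord\cP(g)\}$. Put $d=\ord\cP(g)-t$. By Proposition~\ref{prop:period}, $2d=\ord\lambda_g(1)+\ord\lambda_{g\otimes\chi_K}(1)$. We conclude by Theorem~\ref{thm:int} and Proposition~\ref{prop:transfer}(c).
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:proofA}

The newform $f$ of $E$ is eligible, and (H1) holds. Condition (H2) is clear unless $K\subset\Q(E[p])$. In that case \eqref{Heeg} forces $K=\Q(\sqrt{-p})$, with $p\nmid N$ and $p\geq7$. The two tame inertia characters of $E[p]$ at $p$ then have a ratio of order $p\pm1>2$. So $\bar\rho\not\cong\bar\rho\otimes\chi_K$, and (H2) holds again.

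By \eqref{irr}, $\phi=[p^b]\circ\phi'$ for some $b$, with $\phi'$ surjective on Tate modules. Passing from $\phi'$ to $\phi$ multiplies both the Manin constant and the classes by $p^b$. So Lemma~\ref{lem:tam} and Corollary~\ref{cor:main} give, for each $r$,
\begin{equation}\label{eq:final}
\Z_p\cdot\kappa_r=p^{d}\cdot c_\phi\Tam_E\cdot\#M_r\cdot\rH^1_{\mathcal F(r)}(K,T/I_rT),
\end{equation}
where $d=0$ if (ii) holds, and $d>0$ otherwise. This proves the divisibility. It also shows that $\mathscr M_\infty>\ord(c_\phi\Tam_E)$ if (ii) fails.

Suppose that (ii) holds, and fix $k>\ord(c_\phi\Tam_E)$. Add to $r$, one at a time, Kolyvagin primes $\ell$ with $I_\ell\subset p^k\Z_p$ whose localization is nonzero on each nonzero eigenspace of $\cS(r,1)[p]$. They exist by Corollary~\ref{cor:cheb}. By Lemma~\ref{lem:sel}, the pair of dimensions eventually alternates between $(1,0)$ and $(0,1)$. Thus for every large $\nu$ there is $r$ with $\nu(r)=\nu$, $I_r\subset p^k\Z_p$ and $M_r=0$. For such $r$, \eqref{eq:final} gives $\mathscr M(r)=\ord(c_\phi\Tam_E)$. Hence (i) holds.\qed

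\section{Eisenstein congruences}

\subsection{Preliminaries}

Let $K$ now be an imaginary quadratic field of discriminant less than $-4$ in which $p$ splits. Let $\Gamma^{\rm ac}$ be the Galois group of its anticyclotomic $\Z_p$-extension, and let $\mathcal W$ be the completion of $\Z_p^{\rm ur}$. Fix a tame level admitting Heegner points. Let $\mathcal V$ be the module of $p$-adic modular forms of weight zero and of that level, with coefficients in $\Z_p$ and killed by $U_p$. Serre--Tate expansions at CM points define a linear map $\Theta:\mathcal V\to\mathcal W[[\Gamma^{\rm ac}]]$ (see \cite[\S3]{CH}). It satisfies
\begin{equation}\label{eq:theta}
\Theta(G)(1)=\sum_{\sigma\in\Gal(K[1]/K)}G(x^\sigma),\qquad\Theta(G(\mathsf q^\ell))=\gamma_{\mathfrak l}\cdot\Theta(G).
\end{equation}
Here $x$ is a Heegner point of conductor one. In the second formula $\ell\neq p$ is split, $G$ has level dividing the fixed level divided by $\ell$, and $\gamma_{\mathfrak l}$ is the Frobenius of a prime $\mathfrak l\mid\ell$ that does not depend on $G$.

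For a newform $F$ of even weight $k$ and trivial character, put $G_F=\sum_{p\nmid n}a_n(F)n^{-k/2}\mathsf q^n$. Then $\Theta(G_F)$ is the square-root $p$-adic $L$-function of Bertolini--Darmon--Prasanna. We always use the self-dual twist of the Galois representation of $F$.

\begin{thm}\label{thm:FW}
Let $F$ be a newform of weight $k\equiv2\pmod{2(p-1)}$, trivial character, and level $qM_F$ prime to $p$. Assume that the prime $q\nmid M_F$ ramifies in $K$, that $a_q(F)=-q^{k/2-1}$, that all primes dividing $2pM_F$ split in $K$, and that $\bar\rho_F|_{G_K}$ is absolutely irreducible. Let $X(F)$ be the Pontryagin dual of Greenberg's Selmer group of $F$ over the $\Z_p^2$-extension of $K$, which is relaxed at one prime above $p$ and unramified at all other primes.
\begin{itemize}
\item[(a)] \textup{(Fouquet--Wan)} After inverting $p$, the characteristic ideal of $X(F)$ is divisible by the two-variable Greenberg $p$-adic $L$-function $\mathcal L^{\rm Gr}(F)$.
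\item[(b)] After inverting $p$, the anticyclotomic projection of $\mathcal L^{\rm Gr}(F)$ is a unit times $\Theta(G_F)^2$.
\item[(c)] \textup{(Hsieh)} $\Theta(G_F)$ has $\mu$-invariant zero.
\end{itemize}
\end{thm}

\begin{proof}
Part (a) is a case of \cite[Thm.~4.41]{FW}, which extends \cite{CLW}. Part (b) follows by comparing interpolation formulae; see \cite[\S3.3]{CH}, and \cite{Cas}, where (a) and (b) are combined in the same way. Part (c) is \cite[Thm.~B]{Hsi}.
\end{proof}

\subsection{Descent computations}

Let $h$ be an eligible newform of level $p^aqM'$, with $M'$ prime to $pq$. Assume that $q\equiv-1\pmod p$, that $a_q(h)=-1$, and that $M'$ has a prime factor congruent to $-1$ modulo $p$. Assume also that $q$ ramifies in $K$, that all primes dividing $2pM'$ split in $K$, and that (H2) holds. Then $t_q(h,1)=t_q(h,\chi_K)=0$, and hence $t(h,1)=t(h,\chi_K)$. Let $y_K\in\Hf(K,T_h)$ be the class of the Heegner point, and let $\ind(y_K)$ be its index of divisibility.

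\begin{prop}\label{prop:lower}
Suppose that $\Hf(K,T_h)$ has rank one, and that its generator has non-torsion localization above $p$. Then $y_K\neq0$, and
\[
2\ind(y_K)\leq\len\bigl(\Sel(K,A_h)_{/\rm div}\bigr)+2\,t(h,1).
\]
\end{prop}

\begin{proof}
\emph{Step 1: changing the weight.} Fix a large integer $j$. For $d$ divisible by $2(p-1)p^j$, let $L_d$ be the lattice of homogeneous polynomials of degree $d$ in $\Q_p[X,Y]$ that take integral values on $\Z_p^2$. Twist it by $\det^{-d/2}$, so that $\mathrm{PGL}_2(\Z_p)$ acts. Evaluation embeds $L_d/p^j$ equivariantly in the module of continuous functions $\mathbb P^1(\Z_p)\to\Z/p^j$.

Any given function lies in the image when $d$ is large. Indeed, suppose it is supported where $X$ is a unit. By Mahler's theorem it agrees there modulo $p^j$ with $P(Y/X)$, for some polynomial $P$ over $\Q_p$, and $X^dP(Y/X)$ represents it for large $d$. The other chart is symmetric.

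Consider automorphic forms with trivial central character on the definite quaternion algebra of discriminant $q$, of Eichler level $M'$, with $w_q=-1$. They form an exact functor of the coefficient module, because our assumption on $M'$ makes the stabilizers of order prime to $p$. The Jacquet--Langlands transfer of $h$ is a form with coefficients in the functions on $\mathbb P^1(\Z/p^a)$. For large $d$, it therefore gives an eigenvector of order $p^j$ in the reduction modulo $p^j$ of the $L_d$-valued forms. Let $\TT$ be the algebra of good Hecke operators on the latter, localized at $\bar\rho_h$. We obtain
\[
\theta:\TT\to\Z/p^j,\qquad T_\ell\mapsto a_\ell(h).
\]
The ring $\TT$ is reduced, finite and flat. Its $\overline\Q_p$-points are given by $T_\ell\mapsto\ell^{1-k/2}a_\ell(F)$, for newforms $F$ of weight $k=d+2$ that satisfy the hypotheses of Theorem~\ref{thm:FW} with $M_F\mid M'$.

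\emph{Step 2: a divisibility over $\TT$.} Put $T_{q^i}=(-1)^i$ and $\mathcal G=\sum_{(n,pM')=1}T_nn^{-1}\mathsf q^n$. Each specialization of $\mathcal G$ is a $p$-adic modular form of weight zero and level $qM'^3$. So $\mathcal G\in\mathcal V\otimes\TT$, by the $\mathsf q$-expansion principle. By \eqref{eq:theta}, $\Theta(\mathcal G)$ specializes at $F$ to
\[
\Theta(G_F)\prod_{\ell\mid M'}P_{F,\ell}(\gamma_{\mathfrak l}),
\]
where $P_{F,\ell}$ is the Euler polynomial at the central point. By Theorem~\ref{thm:FW}(c), and since $\gamma_{\mathfrak l}\neq1$, the series $\Theta(\mathcal G)$ is nonzero modulo the maximal ideal of $\TT\otimes\mathcal W$.

Let $\mathcal T$ be the rank two Galois representation over $\TT$, twisted by the universal character of the $\Z_p^2$-extension of $K$. Define a Selmer complex $C$ for $\mathcal T$ as follows. For each $\ell\mid pM'$, impose the relaxed condition at one prime above $\ell$ and the strict condition at the other. At the prime $\mathfrak q\mid q$, impose $\RG(K_{\mathfrak q},\mathcal T^+)$, where $\mathcal T^+$ comes from the line on which $\Fr_q$ acts by $-q$. This line is Galois stable, as it is so at every point of $\TT$.

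The complex $C$ is perfect and has Euler characteristic zero. By (H2) and duality, its reduction has cohomology only in degrees $1$ and $2$. So $C$ is represented by a square matrix, whose determinant $\Delta$ commutes with base change.

Specialize at $F$ and invert $p$. The condition at $\mathfrak q$ becomes the unramified one. Choose the labelling at $p$ to match $X(F)$. With unramified conditions at $M'$, the determinant would be divisible by the characteristic ideal of $X(F)$. Relaxing the condition at a prime $v$ multiplies it by $P_{F,\ell}(\gamma_v^{\pm1})$, and making the condition strict at $\bar v$ multiplies it by $P_{F,\ell}(\gamma_{\bar v}^{\mp1})$. The sign depends only on the convention for the universal character. In $\Gamma^{\rm ac}$ we have $\gamma_{\bar v}=\gamma_v^{-1}$, so we can label the primes, independently of $F$, to make both factors equal to $P_{F,\ell}(\gamma_{\mathfrak l})$.

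By Theorem~\ref{thm:FW}(a) and (b), $\Theta(\mathcal G)^2$ then divides the anticyclotomic projection $\Delta^{\rm ac}$ at every point $F$, after inverting $p$. Divide $\Delta^{\rm ac}$ by $\Theta(\mathcal G)^2$ using Weierstrass division over $\TT\otimes\mathcal W$. The remainder vanishes at every point, so it is zero. Now apply $\theta$ and the trivial character, and let $j\to\infty$. We obtain
\begin{equation}\label{eq:ineq}
2\ord\Bigl(\Theta(G_h)(1)\prod_{\ell\mid M'}P_\ell\Bigr)\leq\len\rH^2(C_h),
\end{equation}
where $C_h$ is the Selmer complex of $T_h$ with the same local conditions, and $P_\ell=L_\ell(h,1)^{-1}$.

\emph{Step 3: evaluating both sides.} Let $x$ generate $\Hf(K,T_h)$, and let $i$ be its index in $\Hf(\Q_p,T_h)$ modulo torsion. This index is the same at both primes above $p$, since $x$ is an eigenvector of complex conjugation. Put $b_\ell=\len\rH^0(\Q_\ell,A_h)$ and $s=\len\Sel(K,A_h)_{/\rm div}$.

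The function $G_h$ is the $p$-depletion of the Coleman primitive of $\omega_h$ on the ordinary component through $\infty$. So \eqref{eq:theta} gives the $p$-adic Waldspurger formula $\Theta(G_h)(1)=P_p\log_h(y_K)$, up to a unit. This is due to \cite{BDP} when $a=0$; for arbitrary $a$ see \cite[App.~A]{LZZ} and the proof of \cite[Thm.~1.16]{KL}. By the definition of $t(h,1)$, the left side of \eqref{eq:ineq} therefore equals
\[
2\Bigl(\ind(y_K)+i+\sum_{\ell\mid pM'}b_\ell-t(h,1)\Bigr).
\]

By duality, $\rH^2(C_h)^\vee$ is an extension of a Selmer group $\Sigma\subset\rH^1(K,A_h)$ by a group of length $\sum_{\ell\mid pM'}b_\ell$. The group $\Sigma$ is relaxed at one prime and strict at the other above each $\ell\mid pM'$. It is strict at $\mathfrak q$, where there is no further contribution because $\rH^1(K_{\mathfrak q},A_h^+)=\rH^0(K_{\mathfrak q},A_h/A_h^+)=0$. We bound $\Sigma$ in three stages.
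\begin{itemize}
\item Making the conditions at $\ell\mid M'$ strict lowers the length by at most $\sum_{\ell\mid M'}\len\rH^1(\Q_\ell,A_h)=\sum_{\ell\mid M'}b_\ell$.
\item Replacing the relaxed condition above $p$ by the finite one lowers it by at most $b_p+i$, since the singular parts of the remaining classes are orthogonal to $x$.
\item What is left is the kernel of $\Sel(K,A_h)\to\Hf(\Q_p,A_h)\cong\Q_p/\Z_p$, which has length $s+i$.
\end{itemize}
Thus $\len\rH^2(C_h)\leq s+2i+2\sum_{\ell\mid pM'}b_\ell$. Substituting into \eqref{eq:ineq} proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

By Theorem~\ref{thmA} and \eqref{eq:final}, it is enough to show that $\lambda_f\in\Lambda^\times$ when $f$ is the newform of $E$ or of $E^K$.

Choose any imaginary quadratic field satisfying (H1) and (H2) for $f$. Let $g$ be a newform given by Proposition~\ref{prop:lift}, with $m$ large. By Proposition~\ref{prop:transfer}, $\Sel(\Q,A_g)=0$, and it suffices to prove that $\lambda_g\in\Lambda^\times$. The level of $g$ has two admissible prime factors of sign $-1$. Let $q$ be one of them; we have $q>3$ since $m$ is large.

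By \cite[Thm.~B]{Nek3}, $g$ has root number $+1$. Consider the imaginary quadratic fields $K'$ in which $q$ ramifies, while $2$, $p$ and all other primes dividing the level of $g$ split. They satisfy (H1) for $g$. They also satisfy (H2), because $\bar\rho$ is unramified at $q$. In particular $g\otimes\chi_{K'}$ has root number $-1$. By \cite[Thm.~B]{FH}, we can choose $K'$ with $L'(g\otimes\chi_{K'},1)\neq0$.

By the theorem of Gross--Zagier and Kolyvagin--Logachev \cite{KoL}, $\Hf(K',V_g)$ is then one-dimensional. It is spanned by the class of a non-torsion rational point on the abelian variety of $g\otimes\chi_{K'}$. This variety is simple over $\Q$, so the multiples of the point are Zariski dense. By the $p$-adic analytic subgroup theorem \cite{FP}, its logarithm along every nonzero algebraic differential is nonzero (this use of the theorem is due to \cite{BSW}). So Proposition~\ref{prop:lower} applies to $(g,K')$.

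Now apply Corollary~\ref{cor:main} to $(g,K')$, with $r=1$ and $k$ large. Here $\kappa_1=y_{K'}\neq0$ and $\cS(1,1)\cong\Z/p^k\oplus\Sel(K',A_g)_{/\rm div}$. We obtain
\[
\ind(y_{K'})=t(g,1)+d+\tfrac12\len\Sel(K',A_g)_{/\rm div},\qquad d\geq0.
\]
Proposition~\ref{prop:lower} forces $d=0$. Hence $\lambda_g$ is a unit, and so is $\lambda_f$.\qed

\begin{thebibliography}{BCGS}
\bibitem[BD]{BD} M.~Bertolini and H.~Darmon, \emph{Iwasawa's Main Conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[BCGS]{BCGS} A.~Burungale, F.~Castella, G.~Grossi and C.~Skinner, \emph{Non-vanishing of Kolyvagin systems and Iwasawa theory}, arXiv:2312.09301.
\bibitem[BSW]{BSW} A.~Burungale, C.~Skinner and X.~Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.
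\bibitem[Buz]{Buz} K.~Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).
\bibitem[CST]{CST} L.~Cai, J.~Shu and Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).
\bibitem[Car]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[Cas]{Cas} F.~Castella, \emph{Erratum to ``On the $p$-part of the Birch--Swinnerton-Dyer formula for multiplicative primes''}, available from the author's web page.
\bibitem[CH]{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
\bibitem[CLW]{CLW} F.~Castella, Z.~Liu and X.~Wan, \emph{Iwasawa--Greenberg main conjecture for non-ordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$}, Forum Math. Sigma 10 (2022).
\bibitem[CS]{CS} F.~Castella and T.~Sano, \emph{On refined nonvanishing conjectures by Kurihara and Kolyvagin}, arXiv:2601.14504.
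\bibitem[Che]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414 (2014).
\bibitem[DT]{DT} F.~Diamond and R.~Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. 115 (1994).
\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem[FW]{FW} O.~Fouquet and X.~Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem[FP]{FP} C.~Fuchs and D.~H.~Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).
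\bibitem[HR]{HR} \emph{Higher-rank Euler system arguments without big-image hypotheses}, preprint, arXiv:2612.43967.
\bibitem[How1]{How1} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[How2]{How2} B.~Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. 597 (2006).
\bibitem[Hsi]{Hsi} M.-L.~Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).
\bibitem[Jet]{Jet} D.~Jetchev, \emph{Global divisibility of Heegner points and Tamagawa numbers}, Compos. Math. 144 (2008).
\bibitem[Kat]{Kat} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[Kha]{Kha} C.~Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003).
\bibitem[Kim]{Kim} C.-H.~Kim, \emph{On the arithmetic of Tate--Shafarevich groups via Kolyvagin's conjecture}, arXiv:2609.15328.
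\bibitem[Kol]{Kol} V.~Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).
\bibitem[KoL]{KoL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[KL]{KL} D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma 7 (2019).
\bibitem[LZ]{LZ} A.~Lei and L.~Zhao, \emph{Kolyvagin's conjecture at non-ordinary primes}, arXiv:2609.13088.
\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[LZZ]{LZZ} Y.~Liu, S.~Zhang and W.~Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).
\bibitem[MS]{MS} J.~Manning and J.~Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. 379 (2021).
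\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem[Nek1]{Nek1} J.~Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. 107 (1992).
\bibitem[Nek2]{Nek2} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[Nek3]{Nek3} J.~Nekov\'a\v r, \emph{Some consequences of a formula of Mazur and Rubin for arithmetic local constants}, Algebra Number Theory 7 (2013).
\bibitem[OAI]{OAI} OpenAI, \emph{Exact Birch--Swinnerton-Dyer Formula from Low Selmer Corank}, preprint (2026), github.com/openai/math.
\bibitem[Rib1]{Rib1} K.~Ribet, \emph{Congruence relations between modular forms}, Proc. ICM (Warsaw, 1983).
\bibitem[Rib2]{Rib2} K.~Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).
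\bibitem[RT]{RT} K.~Ribet and S.~Takahashi, \emph{Parametrizations of elliptic curves by Shimura curves and by classical modular curves}, Proc. Nat. Acad. Sci. USA 94 (1997).
\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem[Zh1]{Zh1} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).
\bibitem[Zh2]{Zh2} W.~Zhang, \emph{The Birch--Swinnerton-Dyer conjecture and Heegner points: a survey}, Current Developments in Mathematics 2013.
\end{thebibliography}

\end{document}
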